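\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Nd}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\q}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disk}{Disk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The Local Petaloid Law]{Local Spectra of Random Polynomial Matrices: Universality in Every Degree}
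\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the microscopic statistics of the zeros of $\det P(z)$, where $P$ is an $N\times N$ elliptic polynomial matrix whose entries have all moments. The degree may grow with $N$ at any rate, and the coefficients may carry arbitrary weights. Wherever the covariance of the entries is nondegenerate, and outside a set of negligible mass, the two-dimensional part of the spectrum converges locally to the Ginibre process, or to its complex symmetric analogue when $P^\top=P$.

In particular, for $P(z)=\sum_jc_j(z)A_j$ with independent i.i.d.\ or Wigner matrices $A_j$, the spectrum seen from a uniformly chosen eigenvalue has a limit that does not depend on the polynomials $c_j$, their degrees, or the laws of the entries. Nothing of this kind holds for scalar random polynomials. For Hermitian coefficients and fixed degree, we also show that the real part of the petaloid law has sine-process statistics.
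\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a large random matrix can be examined on two scales. On the global scale one sees the semicircle law for Hermitian matrices and the circular law for matrices with independent entries. On the scale of the gaps between eigenvalues one sees the sine process in the first case \cite{BEYY} and the Ginibre process in the second \cite{MO}. The global shape changes from model to model, while the local picture is expected to depend only on symmetry.

In the \emph{polynomial eigenvalue problem} (PEP), the matrix $zI-A$ is replaced by an $N\times N$ matrix $P(z)$ of polynomials of degree $d$, and the eigenvalues are the zeros of $\det P$. Shah and Zeng \cite{SZ} found the global law for monic $P$ with elliptic coefficients and fixed $d$. Their \emph{petaloid law} has a two-dimensional part and a part carried by curves. They also studied its limit when $d\to\infty$ after $N\to\infty$.

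This leaves two questions: what the spectrum looks like locally, and what happens when $d$ and $N$ grow together. The PEP lies between random matrices ($d=1$) and random polynomials ($N=1$), and these suggest opposite answers. The local statistics of the zeros of $\sum a_\ell\xi_\ell z^\ell$ depend on the weights $a_\ell$ \cite{TV2}. At one extreme, the zeros of $\xi_0+\xi_1z^d$ form a regular polygon.

We show that the matrix behavior prevails as soon as $N\to\infty$, however large $d$ is. Here is a special case. Let $A_1,A_2,\dots$ be independent matrices with centered i.i.d.\ entries, such as random signs. For each $N$, choose any finite family of coprime polynomials $c_j$, not all constant, and put
\[P(z)=\sum_jc_j(z)A_j.\]
Pick an eigenvalue uniformly at random and magnify the spectrum around it by an explicit factor. The result converges to the Ginibre process seen from one of its points.

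There are two obstacles. First, near a point $z_0$ the spectrum is governed by the pair $P(z_0),P'(z_0)$. These matrices are dependent and have no invariance. We add a small Gaussian component and show that the singular vectors of $P(z_0)$ can be rotated almost freely, one scale at a time. This turns $P'(z_0)$ into an independent Gaussian matrix on the bottom singular subspace. Second, polynomials of unrestricted degree may vary on many scales at once. We view $P$ as a holomorphic curve in projective space and show that every such curve is regular on most of its area, with constants free of the degree.

These steps give Theorem~\ref{main}, the local petaloid law. Corollary~\ref{examples} applies it to independent coefficients, including the monic model of \cite{SZ} with $d$ and $N$ growing at arbitrary relative rates. Our last result, Theorem~\ref{real}, treats the real eigenvalues. We do not treat the boundaries of the petals or the points where the petals meet the curves.

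\subsection{Related work}
Global laws for random polynomial matrices were obtained in \cite{BN,SZ}, and Krishnapur \cite{Kri} found exactly solvable matrix-valued random analytic functions. Global laws for general noncommutative polynomials in random matrices were proved recently in \cite{CKMYZ,Han}. Local statistics for self-adjoint ones are found in \cite{GHW}. We know of no earlier local universality theorem for the PEP with $N\to\infty$ and $d\ge2$.

For $zI-A$ with i.i.d.\ entries, Tao and Vu \cite{TV1} proved bulk universality under four matching moments. That condition was removed by Maltsev and Osman \cite{MO}, and in the real case in \cite{DY,Osm}. We keep their three steps (local law, Gaussian component, comparison), but our second step uses no exact formula for correlation functions. The bulk statistics of complex symmetric matrices are called class $\mathrm{AI}^\dagger$ in physics \cite{HKKU,AAKP,CXLR}.

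The closest work to our description of the limit is that of Vianna \cite{Via}. He introduced the function $\Xi$ below for $\beta=2$, with its expansion in orthogonal principal minors. He proved convergence to it at the origin for $A-zB$, where $A$ and $B$ are independent i.i.d.\ matrices. That independence is what we have to do without.

Several other ingredients have precedents. Lemma~\ref{local} is a weak form of the local law of \cite{AK}. Singular vector overlaps are bounded by resolvent methods in \cite{CEHS}. Conditioning on distant particles comes from \cite{BEY}. Lemma~\ref{charts} combines the counting of inverse branches from complex dynamics \cite{Lyu} with an argument of Offord and Sodin \cite{Sod}.

\subsection{Notation and terminology}
Eigenvalues are counted with multiplicity, and $P$ has none if $\det P\equiv0$. Singular values are listed increasingly, $s_1\le s_2\le\cdots$. The norms $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_1$ are the operator, Frobenius and trace norms, and $M_I$ is a principal submatrix. Point configurations carry the vague topology, and $\dist$ is a bounded metric for convergence in law. Integrals over subsets of $\C$ are with respect to area. An event has \emph{overwhelming probability} if it fails with probability $O(N^{-D})$ for every $D$. Constants $c,C>0$ never depend on $N$ or $d$.

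\section{The Local Petaloid Law}

The proof of Theorem~\ref{main} combines two statements. The limit is universal at every \emph{regular} point, and most points are regular. We first set up the model and the limit. We then prove the second statement and deduce the theorem. The first statement is proved in Section~\ref{sec:point}.

\subsection{Elliptic polynomial matrices}

\begin{definition}\label{model}
An \emph{elliptic polynomial matrix} has the form $P(z)=p(z)I-N^{-1/2}(q_{ij}(z))_{i,j\le N}$. Here $p$ is a deterministic polynomial and the $q_{ij}$ are centered random polynomials, all of degree at most $d$, such that:
\begin{enumerate}
\item the $q_{ii}$ and the pairs $(q_{ij},q_{ji})$, $i<j$, are independent, and the pairs are copies of $\q=(q_1,q_2)$;
\item $\E|q_1(z)|^2=\E|q_2(z)|^2=:\sigma^2(z)$ for all $z$;
\item $\E|q_{ij}(z)|^k\le C_k\sigma(z)^k$ for all $i,j,k,z$;
\item the polynomial $f=(p,q_1)$, with values in the Hilbert space $\C\oplus L^2$, has degree $d\ge1$ and no zeros.
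\end{enumerate}
Put $\beta=1$ if $q_1=q_2$, so that $P^\top=P$, and $\beta=2$ otherwise. Everything except $\beta$ and the $C_k$ may depend on $N$.
\end{definition}

The last condition is a normalization: a zero of $f$ is a common factor of all the entries and can be divided out. By polarization, (2) gives $\E q_1(z)\overline{q_1(w)}=\E q_2(z)\overline{q_2(w)}$.

Let $g(z)=\E q_1(z)q_2(z)$. Where $|g|<\sigma^2$, define
\begin{equation}\label{density}
b=\frac{\sigma^2p-g\bar p}{\sigma^4-|g|^2},\qquad \theta=\sigma^2|b|^2,\qquad
L=\tfrac12\big(\log\sigma^2+\Re(\bar pb)-1\big),\qquad \varrho=\frac1{2\pi}\Delta L .
\end{equation}
The \emph{petals} are $\A=\{|g|<\sigma^2,\ \theta<1\}$. For $p=z^d$, the function $\varrho/d$ on $\A$ is the two-dimensional density in \cite{SZ}. It is nonnegative on $\A$, because Lemma~\ref{local} exhibits $L$ there as a limit of subharmonic functions. If $z_1,z_2,\dots$ are the eigenvalues, we study
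\[Z_z=\sum_j\delta_{\sqrt{\pi N\varrho(z)}\,(z_j-z)},\]
and set $Z_z=0$ unless $z\in\A$ and $\varrho(z)>0$.

Let $\Nd_\delta$ be the set where $\sigma>0$ and the covariance matrix of $\q(z)\in\R^4$ is at least $\delta\sigma^2I$. When $\beta=1$ we use $q_1(z)\in\R^2$ instead. On $\Nd_\delta$ we have $|g|\le(1-2\delta)\sigma^2$. Under the covariance condition of \cite{SZ} with $\tau=0$, the sets $\Nd_\delta$ cover $\A$. Multiplying $P$ by a zero-free holomorphic function changes none of $\theta,\varrho,\Nd_\delta$.

\subsection{The limiting process}
Let $\M_2$ be the space of complex $N\times N$ matrices and $\M_1$ the subspace of symmetric ones. Throughout, $G\in\M_\beta$ has density proportional to $\exp(-\beta N\|G\|_F^2/2)$. The variables $x_k=(Ns_k(G))^2$ have the Laguerre density
\begin{equation}\label{laguerre}
\text{const}\cdot\prod_{i<j}(x_j-x_i)^\beta\exp\Big(-\frac\beta{2N}\sum_kx_k\Big).
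\end{equation}
By \cite[Theorem 1]{RR}, the finite-dimensional distributions of $(Ns_k(G))_k$ converge to those of a sequence $0<\lambda_1<\lambda_2<\cdots$.

\begin{lemma}\label{gauss}
The variable $x_1$ is exponential with rate $\beta/2$ and independent of $(x_k-x_1)_k$. Moreover, $\Pr(\exists k:Ns_k(G)<ak^{3/4})\le Ca^2$. The same statements hold in the limit.
\end{lemma}
\begin{proof}
The first claim is read off from \eqref{laguerre}. Next, the $x_k/N$ are distributed as the eigenvalues of $WW^*$, where $W$ is a standard complex $N\times N$ or real $N\times(N+1)$ Gaussian matrix. Delete $k$ rows to get $W'$. The inverse Wishart mean gives $\E\tr(W'W'^*)^{-1}=(N-k)/k$, so interlacing gives $\E x_{2k}^{-1}\le k^{-2}$. Apply Markov's inequality and sum over dyadic $k$.
\end{proof}

Let $\Gamma$ be an infinite Gaussian array, independent of $\lambda$, whose $N\times N$ corners are distributed as $\sqrt NG$. Define
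\begin{equation}\label{Xi}
\Xi(\zeta)=\sum_{I\subset\mathbb N\text{ finite}}\zeta^{|I|}\frac{\det\Gamma_I}{\prod_{k\in I}\lambda_k}
=\lim_{n\to\infty}\det\Big(\delta_{ij}+\zeta\frac{\Gamma_{ij}}{\lambda_i}\Big)_{i,j\le n}.
\end{equation}
Given $\lambda$, the terms are orthogonal, since $\Gamma$ and $D\Gamma D$ have the same law for diagonal unitary $D$. Also $\E|\det\Gamma_I|^2\le4^{|I|}|I|!$. Using $\prod_{k\in I}k\ge|I|!$, for every $B>0$ we have
\begin{equation}\label{sum}
\sum_IB^{|I|}|I|!\prod_{k\in I}k^{-3/2}\le\sum_m\frac{B^m}{(m!)^{1/4}}\Big(\sum_kk^{-5/4}\Big)^m<\infty .
\end{equation}
So by Lemma~\ref{gauss} the series converges in conditional $L^2$, locally uniformly in $\zeta$, to an entire function with $\Xi(0)=1$. We write $\Z_\beta$ for its zero process.

\subsection{Regular points}

\begin{definition}
A point $z_0\in\Nd_{1/\Lambda}$ is \emph{$\Lambda$-regular} if $\theta(z_0)\le1-1/\Lambda$ and there is a zero-free holomorphic function $h$ on some $\disk(z_0,r)$ such that
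\[\|hf\|\le\Lambda\text{ on the disk},\qquad |h(z_0)|\sigma(z_0)\ge1/\Lambda,\qquad r^2\varrho(z_0)\ge1/\Lambda .\]
\end{definition}

We call $z\mapsto(hP)(z_0+rz)$ a \emph{chart}. By Cauchy's estimates, in a chart all derivatives of $p,\sigma^2,g$ are bounded on $\disk(0,1/2)$, whatever the degree.

\begin{theorem}\label{point}
For every $\Lambda$, $\dist(Z_z,\Z_\beta)\to0$ as $N\to\infty$, uniformly over $\Lambda$-regular points $z$.
\end{theorem}

To find regular points we use the Fubini--Study density of the curve $f$,
\[\omega=\partial\bar\partial\log\|f\|^2,\qquad\int_\C\omega=\pi d .\]

\begin{lemma}\label{charts}
There are absolute constants $c,C$ with the following property. For $0<\eps<c$ there is a set $E$ with $\int_E\omega\le C\eps^2d$ such that, for each $z\notin E$, some holomorphic $h$ satisfies $C^{-1}\le\|hf\|\le C$ on $\disk(z,r(z))$, where $r(z)=c\eps/\sqrt{\omega(z)}$.
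\end{lemma}
\begin{proof}
Apply two independent standard complex Gaussian linear functionals to $f$, obtaining polynomials $F_1,F_2$. They are almost surely coprime. Put $\phi=F_1/F_2$ and $m=|\phi'|^2/(1+|\phi|^2)^2$. Fix $z$ with $\omega(z)>0$. Splitting $f'(z)$ into components parallel and orthogonal to $f(z)$ shows that
\[\frac{m(z)}{\omega(z)}\overset{\text{law}}=\frac{|\xi_1\xi_4-\xi_2\xi_3|^2}{(|\xi_1|^2+|\xi_2|^2)^2}\]
for independent standard complex Gaussians $\xi_i$. So there is an absolute $a>0$ with $\Pr(a\le m/\omega\le1/a)\ge0.9$. Also $\phi(z)$ is uniform on the Riemann sphere.

Let $B(w)$ be the spherical disk of radius $\eps$ about $w$. Call $z$ \emph{bad} if its component in $\phi^{-1}(B(\phi(z)))$ contains $\infty$ or a critical point of $\phi$. By the Riemann--Hurwitz formula, a component of $\phi^{-1}(B(w))$ with $k$ critical points has degree at most $k+1$. Hence the number of bad preimages of $w$ is at most twice the number of critical points mapped into $B(w)$, plus one if $\phi(\infty)\in B(w)$. There are at most $2d-2$ critical points. Integrating over $w$ and using the area formula gives $\int_{\text{bad}}m\le C\eps^2d$. Taking expectations,
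\[\int_\C\omega(z)\Pr\big(z\text{ is bad},\ m(z)\ge a\omega(z)\big)\le C\eps^2d .\]
Let $E$ be the set where this probability exceeds $0.1$ or $\omega=0$.

Fix $z\notin E$. With probability at least $1/2$, the point $z$ is not bad, $m(z)\le\omega(z)/a$, and $0\notin B(\phi(z))$. In that case $\phi$ has a univalent inverse branch $B(\phi(z))\to\C$ through $z$. By Koebe's one-quarter theorem its image contains $\disk(z,r(z))$, so $F_1$ has no zero in that disk.

Let $H$ be the event that $F_1$ has no zero there. The function $u(y)=\E[\log|F_1(y)|\mid H]$ is harmonic on the disk. Since $F_1(y)/\|f(y)\|$ is a standard Gaussian and $\Pr(H)\ge1/2$, we have $|u-\log\|f\||\le C$. Take $h$ with $\log|h|=-u$.
\end{proof}

\begin{proposition}\label{most}
For all $\delta,\eps>0$ there is $\Lambda=\Lambda(\delta,\eps)$ such that every elliptic polynomial matrix has a Borel set $\mathcal R$ of $\Lambda$-regular points with $\int_{(\A\cap\Nd_\delta)\setminus\mathcal R}\varrho\le\eps d$.
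\end{proposition}
\begin{proof}
We first claim that $\varrho\le C_\delta\omega$ on $\A\cap\Nd_\delta$. Multiply $f$ by a scalar holomorphic function so that, at the given point, $\|f\|=1$ and $f'\perp f$. Then $\|f'\|^2=\omega$. Hence $p',g',\partial\sigma^2$ are $O(\sqrt\omega)$ and $\partial\bar\partial\sigma^2\le\omega$. On $\A$ we have $|p|\le2\sigma$, so $\sigma\ge c$, and $L$ is a function of $(p,\sigma^2,g)$ with bounded derivatives. As $p$ and $g$ are holomorphic, the chain rule gives the claim.

Discard the set $E$ of Lemma~\ref{charts} and the set where $\varrho<\eps\omega$. This loses $\varrho$-mass at most $C_\delta\eps d$. Let $S$ be what remains of $\A\cap\Nd_\delta$. The points of $S$ with $\theta\le1-\tau$ are regular, with a constant depending only on $\delta,\eps,\tau$. It therefore suffices to show that $S\cap\{\theta>1-\tau\}$ has $\varrho$-mass at most $\eps d$ for some $\tau=\tau(\delta,\eps)$.

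In the chart at $z\in S$ we have $\omega(0)=c^2\eps^2$. By Cauchy's estimates there is $s=s(\delta,\eps)$ such that on $\disk(0,10s)$ the function $\omega$ stays above half of this value, $\sigma\ge c$, and $|g|\le(1-\delta)\sigma^2$. So $\disk(z,sr(z))$ has $\omega$-mass at least $c(\delta,\eps)$. By Vitali's covering lemma, $S\cap\{\omega\ge1/n\}$ is covered by at most $C(\delta,\eps)d$ disks $\disk(z,5sr(z))$, for every $n$. We are reduced to showing that, uniformly over such charts,
\[\int_{\disk(0,5s)}|\varrho|\,\mathbf 1_{|\theta-1|<\tau}\to0\qquad(\tau\to0).\]

Take any sequence of charts and any $\tau\to0$. By Montel's theorem we may assume that $p$, $g$ and $\E q_1(z)\overline{q_1(w)}$ converge. Then $\theta$ and $L$ converge smoothly to real-analytic limits. If the limit of $\theta$ is not identically $1$, its level set is null, and dominated convergence applies. Otherwise, consider the limiting functions. The identities $\sigma^2b+g\bar b=p$ and $\theta=1$ show that $m=\bar b$ solves $gm^2-pm+1=0$. The root is simple because $|gm^2|<1$, so $m$ is holomorphic. Then $L=-\log|m|+\frac12\Re(pm)-\frac12$ is harmonic, and $\varrho\to0$ uniformly.
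\end{proof}

\subsection{Local petaloid law}

\begin{lemma}\label{intensity}
The process $\Z_2$ is the Ginibre process. Both processes $\Z_\beta$ are stationary, with intensity at least $1/\pi$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{point} to $zI-G$, for which $\varrho=1/\pi$. For $\beta=2$ this identifies the limit. Since $Z_{w/\sqrt N}$ is a translate of $Z_0$, it also gives stationarity.

Separating the terms of \eqref{Xi} according to whether $1\in I$ gives
\[|\lambda_1\Xi(\zeta)-\lambda_1-\zeta\Gamma_{11}|\le M|\zeta|(\lambda_1+|\zeta|)\qquad(|\zeta|\le1).\]
By \eqref{sum}, $\E[M^2\mid\lambda]$ is bounded by a finite function of $(\lambda_k^2-\lambda_1^2)_k$, which is independent of $\lambda_1$. So $M$ is tight given $\lambda_1$, uniformly in its value. Suppose $\lambda_1\le(1-\eps)r|\Gamma_{11}|$, $\eps\le|\Gamma_{11}|\le1/\eps$ and $M\le1/\eps$. For small $r$, Rouch\'e's theorem then gives a zero in $\disk(0,r)$. The density of $\lambda_1^2$ at $0$ is $\beta/2$, and $\E|\Gamma_{11}|^2=2/\beta$. Letting $r\to0$ and then $\eps\to0$, a zero occurs with probability at least $(1-o(1))r^2$.
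\end{proof}

Call a sequence of elliptic polynomial matrices \emph{planar} if
\[\lim_{\delta\to0}\liminf_{N\to\infty}\frac1d\int_{\A\cap\Nd_\delta}\varrho\ \ge\ 1 .\]
This is a condition on $p$ and the covariances alone. Write $\E^0$ for the Palm expectation of $\Z_\beta$, that is, the expectation for the process seen from a typical point.

\begin{theorem}[Local petaloid law]\label{main}
Let $P$ be a sequence of elliptic polynomial matrices of arbitrary degrees $d=d(N)$, and let $N\to\infty$.
\begin{enumerate}
\item For every $\delta>0$,
\[\frac1d\int_{\A\cap\Nd_\delta}\dist(Z_z,\Z_\beta)\,\varrho(z)\to0 .\]
\item If the sequence is planar, then for every bounded continuous function $\Psi$ of a configuration,
\[\frac1{Nd}\,\E\sum_j\Psi(Z_{z_j})\to\E^0\Psi .\]
\item If $p$ and the law of $\q$ do not depend on $N$, then $Z_z\to\Z_\beta$ in law at every $z\in\A\cap\bigcup_\delta\Nd_\delta$ with $\varrho(z)>0$.
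\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Theorem~\ref{point}, Proposition~\ref{most} and the bound $\varrho\le C_\delta\omega$. In (3), the point is $\Lambda$-regular for a fixed $\Lambda$.

For (2), let $0\le\Psi\le1$. Choose sets $\mathcal R$ of $\Lambda$-regular points with $\int_{\mathcal R}\varrho\ge(1-\eps)d$ for large $N$. Fix a continuous compactly supported $\chi\ge0$ with $\int\chi=1$. Near $z\in\mathcal R$, the density $\varrho$ changes by a factor $1+o(1)$ over distances $O((N\varrho(z))^{-1/2})$, uniformly in $z$. Hence, for each eigenvalue,
\[\int_{z\in\mathcal R}\pi N\varrho(z)\,\chi\big(\sqrt{\pi N\varrho(z)}\,(z_j-z)\big)\le1+o(1).\]
Multiply by $\Psi(Z_{z_j})$, sum over $j$, and take expectations:
\[\frac{1+o(1)}{Nd}\E\sum_j\Psi(Z_{z_j})\ge\frac\pi d\int_{z\in\mathcal R}\varrho(z)\,\E\sum_{\zeta\in Z_z}\chi(\zeta)\,\Psi\big((1+o(1))(Z_z-\zeta)\big).\]
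By Theorem~\ref{point} and Fatou's lemma, and then letting $\eps\to0$, the lower limit of the left side is at least $\pi\E\sum_{\zeta\in\Z_\beta}\chi(\zeta)\Psi(\Z_\beta-\zeta)$.

There are at most $Nd$ eigenvalues. Taking $\Psi=1$ and using Lemma~\ref{intensity} shows that the intensity is exactly $1/\pi$. So the lower bound equals $\E^0\Psi$. The same bound for $1-\Psi$ gives the matching upper bound.
\end{proof}

\subsection{Independent coefficients}
Consider $P(z)=p(z)I-\sum_jc_j(z)A_j$, where $p$ and the $c_j$ have no common zero and are not all constant. The $A_j$ are independent. The entries of $\sqrt NA_j$ are centered with uniformly bounded moments, and have variance $1$ off the diagonal. We allow four types: complex i.i.d., real i.i.d., Hermitian Wigner, and real symmetric Wigner. In the two complex types we require $\E(A_j)_{12}^2=0$. All the $A_j$ have the same type, and $\beta=1$ for the last type only. Condition (3) of Definition~\ref{model} holds by the Marcinkiewicz--Zygmund inequality.

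\begin{corollary}\label{examples}
The sequence is planar, so that Theorem~\ref{main}(2) applies, in each of these cases:
\begin{enumerate}
\item complex i.i.d.\ coefficients, with arbitrary $p$ and $c_j$;
\item any of the four types, with $p=0$ and arbitrary $c_j$;
\item any of the four types, with $P(z)=z^dI-\sum_{\ell<d}z^\ell A_\ell$ and $d\to\infty$ at any rate.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Here $g=0$ and $\A=\{|p|<\sigma\}\subset\Nd_{1/2}$. Extend $L$ by $\log|p|$ outside $\A$. The extension is locally $C^{1,1}$, has Laplacian $2\pi\varrho\mathbf 1_\A$, and equals $d\log|z|+O(1)$ at infinity. Thus $\int_\A\varrho=d$.

For the other three types, $\Nd_\delta=\{\sigma>0,\ |\sum c_j^2|\le(1-2\delta)\sigma^2\}$.

(2) Here $\Nd_\delta\subset\A$ and $\varrho=\omega/\pi$, which has total mass $d$. Repeat the covering argument of Proposition~\ref{most} with $\theta'=|\sum c_j^2|^2/\sigma^4$ in place of $\theta$. If $\theta'\equiv1$ in a limiting chart, then $\log\sigma^2$ is harmonic there and $\omega=0$. So the mass outside $\Nd_\delta$ is $o(d)$ as $\delta\to0$, uniformly.

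(3) Consider $z=e^{s/d+i\alpha}$ with $|s|\le M$ and $|\sin\alpha|\ge1/M$. Within distance $1/d$ of such points, $\sigma^2\asymp d$, while $p$ and $\sum z^{2\ell}$ are bounded. So the region lies in $\A\cap\Nd_{1/4}$ for large $d$, and Cauchy's estimates give $\varrho=\frac1{2\pi}\Delta\log\sigma+o(d^2)$ on it. Its area is $O(1/d)$. The radial measure $\frac1{2\pi d}\Delta\log\sigma$ gives $\disk(0,e^{s/d})$ the limiting mass $\int_0^1ue^{2su}du\big/\int_0^1e^{2su}du$, which increases from $0$ to $1$. Let $M\to\infty$.
\end{proof}

\section{Universality at a Regular Point}\label{sec:point}

We now prove Theorem~\ref{point}. It suffices to treat an arbitrary sequence of $\Lambda$-regular points, and we work in their charts. Thus $P$ is holomorphic on the unit disk, $|p|,\sigma\le\Lambda$ there, and the base point is $0$. We write $\varrho=\varrho(0)\asymp1$. By Cauchy's formula, the suprema of $q_{ij}$ and its derivatives on $\disk(0,1/2)$ have bounded moments. Constants may depend on $\Lambda$, on the $C_k$, and on a fixed radius $R$. Set
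\[t=N^{-1/2000},\qquad n_m=\lfloor Nt^m\rfloor,\qquad K=n_{1800}=\lfloor N^{1/10}\rfloor,\qquad\gamma=10^{-5},\qquad\xi=10^{-6}.\]

\subsection{Hermitization}
For an $N\times N$ matrix $X$, put
\[H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad\G=(H-i\eta)^{-1},\qquad v_N(\eta)=\frac1N\sum_k\frac\eta{s_k^2+\eta^2}.\]

\begin{lemma}\label{local}
Let $X=pI-Q$, where the diagonal entries of $Q$ and the pairs $(Q_{ij},Q_{ji})$ are independent and centered, and the $\sqrt NQ_{ij}$ have bounded moments. Suppose that for $i\ne j$,
\[N\E|Q_{ij}|^2=\sigma^2+O(N^{-1/2}),\qquad N\E Q_{ij}Q_{ji}=g+O(N^{-1/2}),\]
with $(p,\sigma^2,g)$ in a compact subset of $\{|g|<\sigma^2,\theta<1\}$. There are functions $v(\eta)>0$ and $L(\eta)$, smooth in $(p,\sigma^2,g)$ and $\eta\ge0$, with $L(0)=L$, such that with overwhelming probability
\[|v_N(\eta)-v(\eta)|\le\frac{N^{\xi/4}}{\sqrt{N\eta}},\qquad\Big|\frac1{2N}\log\det(XX^*+\eta^2)-L(\eta)\Big|\le N^{-1/2+\xi}\qquad(N^{-1+\xi}\le\eta\le1),\]
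and all entries of $\G$ are at most $N^{2\gamma}$ in modulus for $\eta\ge N^{-1-\gamma}$.
\end{lemma}
\begin{proof}
View $H$ as an $N\times N$ array of $2\times2$ blocks. The average of the diagonal blocks of $\G$ is $M(v_N,b_N)$ for some $b_N\in\C$, where we set
\[M(v,b)=\begin{pmatrix}iv&b\\\bar b&iv\end{pmatrix},\qquad
\mathcal T(v,b)=\begin{pmatrix}-i(\eta+\sigma^2v)&p-g\bar b\\\bar p-\bar gb&-i(\eta+\sigma^2v)\end{pmatrix}.\]
Schur's formula gives $\G_{ii}^{-1}=\mathcal T(v_N,b_N)+\mathcal E_i$. Let $\G^{(i)}$ be the resolvent with block row and column $i$ removed. It differs from $\G$ by a matrix of rank two and norm at most $2/\eta$. Also $\|\G^{(i)}\|_F^2=\eta^{-1}\Im\tr\G^{(i)}$. The large deviation bounds for quadratic forms in independent variables \cite[Theorem 3.6]{BK} therefore give
\[\|\mathcal E_i\|\le N^{\xi/8}\big(N^{-1/2}+\sqrt{v_N/(N\eta)}+1/(N\eta)\big)\]
with overwhelming probability. By a net, this holds for all $\eta\in[1/N,N]$ at once. The errors in the second moments contribute $O(N^{-1}\|\G^{(i)}\|_F)$ and are included.

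The equation $M^{-1}=\mathcal T$ reads
\[\frac v{v^2+|b|^2}=\eta+\sigma^2v,\qquad\frac b{v^2+|b|^2}=p-g\bar b .\]
With $r=\sigma^2+\eta/v$, it is equivalent to
\[b=b_r:=\frac{rp-g\bar p}{r^2-|g|^2},\qquad\Upsilon(v):=\sigma^2v^2+\eta v+r|b_r|^2-1=0 .\]
After a rotation making $g\ge0$, we have $b_r=\frac{\Re p}{r+g}+i\frac{\Im p}{r-g}$. So $r|b_r|^2$ is nonincreasing in $r>|g|$. Hence $\Upsilon'\ge2\sigma^2v$ and $\Upsilon(0+)\le\theta-1<0$. There is thus a unique solution $(v(\eta),b(\eta))$ with $v>0$, and it is smooth down to $\eta=0$. For bounded $\eta$, the same manipulations show that a nearby pair solving the equation up to an error $\eps$ is within $C\eps$ of it.

For $\eta\ge C_0$ with $C_0$ large, both $\G_{ii}$ and $M(v(\eta),b(\eta))$ have norm at most $1/\eta$. The resolvent identity then gives $|v_N-v|+|b_N-b|\le C\eta^{-2}\max\|\mathcal E_i\|$. Now decrease $\eta$ continuously. As long as $(v_N,b_N)$ is near the solution, $\|\mathcal T^{-1}\|\le1/(\sigma^2v_N)\le C$, so $\G_{ii}=\mathcal T^{-1}+O(\|\mathcal E_i\|)$. Averaging shows that the equation holds up to $O(\max\|\mathcal E_i\|)$. By stability the pair stays near the solution down to $\eta_1=N^{-1+\xi}$. This gives the first estimate and $\|\G_{ii}\|\le C$.

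The equation is the critical point equation in $(v,b)$ of
\[-\tfrac12\log(v^2+|b|^2)+\eta v+\tfrac12\sigma^2v^2+\Re(\bar pb)-\tfrac12\Re(\bar gb^2)-1 .\]
Let $L(\eta)$ be the critical value. Then $L'(\eta)=v(\eta)$ and $L(\eta)=\log\eta+O(\eta^{-2})$ at infinity, and substitution gives $L(0)=L$. Integrating $v_N-v$ from $\eta$ to $N$ proves the second estimate.

Finally, $(H^2+\eta_1^2)^{-1/2}\le C\int_{\eta_1}^\infty\Im\G(y)\,dy/y$, and the right side has diagonal entries $O(\log N)$. For $\eta\ge N^{-1-\gamma}$ we have $|\G|\le N^{\gamma+\xi}(H^2+\eta_1^2)^{-1/2}$. The Cauchy--Schwarz inequality bounds the entries of $\G$.
\end{proof}

Let $v_0$ be $v(0)$ for the parameters at the base point. Suppose the parameters of $X$ are within $o(1)$ of these. Then the first estimate implies
\begin{equation}\label{rigid}
s_k\ge ck/N\quad(k\ge N^{2\xi}),\qquad Nv_0s_k=(1+o(1))\frac{\pi k}2\quad\text{uniformly for }N^{2\xi}\le k\le N^{1-\xi}.
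\end{equation}
The first claim follows from $\#\{s_k\le\eta\}\le2N\eta v_N(\eta)$. For the second, the measure $k^{-1}\sum_j\delta_{Nv_0s_j/k}$ integrates $y/(s^2+y^2)$ to $1+o(1)$ for each $y>0$. By the continuity theorem for Stieltjes transforms, it converges vaguely to $\frac2\pi\,ds$ on $[0,\infty)$.

We also record an identity. Suppose $U^\top P(z)V=\Sigma=\diag(s_k)$ with $U,V$ unitary, and put $D=\eta(\Sigma^2+\eta^2)^{-1/2}$. Direct differentiation gives
\begin{equation}\label{curv}
\partial\bar\partial\log\det(PP^*+\eta^2)=\eta^{-2}\|DU^\top P'(z)VD\|_F^2 .
\end{equation}

\subsection{A Gaussian component}
Let $\q_0,\q_1,\q_2$ be the first three Taylor coefficients of $\q$, and let $\tau=C_1t$. Replace each off-diagonal pair by an independent copy of
\[\wt\q(z)=\sum_{\ell=0}^2z^\ell\Big(\frac B{1-\tau}\q_\ell+\sqrt\tau\,\q^G_\ell+\sqrt\tau\,\chi_\ell\Big).\]
Here $B$ is Bernoulli with mean $(1-\tau)^3$, and $(\q_\ell^G)$ is a centered Gaussian vector with the covariance of $(\q_\ell)$. Further, $\chi_0=0$, and $\chi_1,\chi_2$ are copies of $\sqrt N(G_{12},G_{21})$. These ingredients are independent. Replace $q_{ii}$ by its quadratic Taylor polynomial plus an independent copy of $\sqrt{tN}G_{11}$. Call the result $\wt P$.

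Since $0\in\Nd_{1/\Lambda}$, the Gaussian vector $(\q_\ell^G+\chi_\ell)_{\ell\le2}$ has covariance at least $cI$. So for large $C_1$ we can write
\[\wt P(z)=A(z)+\sqrt t\,G,\]
where $A(\cdot)$ takes values in $\M_\beta$ and is independent of $G$.

The pair $\wt\q$ satisfies (2) of Definition~\ref{model}. The $2$-jets at $0$ of its functions $\sigma^2,g$ differ from the original ones by $O(t)$, so its density at $0$ is $\varrho+O(t)$. At points $|z|\le R/\sqrt N$, the real mixed moments of the values of $\q$ and $\wt\q$ differ by
\begin{equation}\label{match}
0,\qquad O(t/N),\qquad O(N^{-3/2}),\qquad O(t)\qquad\text{in orders }1,2,3,4 .
\end{equation}

Put $X=\wt P(0)$, $A=A(0)$, $Y=\wt P'(0)=A'(0)$ and $\kappa=\beta N/t$. A matrix with independent centered entries with fourth moments $O(N^{-2})$ has expected norm $O(1)$ \cite{Lat}. Splitting into triangular parts gives $\E\|A\|\le C$. Likewise, with probability $1-o(1)$, the first three derivatives of $\wt P$ have norm at most $\log N$ on $\disk(0,1/2)$.

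Let $\mathbb G_k$ be $U(k)\times U(k)$ if $\beta=2$, and its diagonal subgroup if $\beta=1$. Write $U^\top XV=\Sigma$ with $(U,V)\in\mathbb G_N$. This is the singular value or Takagi decomposition, and we choose the free phases uniformly. Given $A(\cdot)$, the density of $((s_k^2)_k,U,V)$ with respect to Lebesgue and Haar measure is proportional to
\begin{equation}\label{joint}
\prod_{i<j}(s_j^2-s_i^2)^\beta\exp\Big(-\frac\kappa2\sum_ks_k^2+\kappa\Re\tr(\Sigma U^\top AV)\Big).
\end{equation}
Write $[M]=U^\top MV$, and let $[M]_k$ be its top-left $k\times k$ corner.

Let $\F_k$ be generated by $A(\cdot)$, $\Sigma$, and the columns of $U,V$ with index above $k$. The first $k$ columns are $(U_0S,V_0S')$ for $\F_k$-measurable frames $U_0,V_0$. Given $\F_k$, the pair $(S,S')\in\mathbb G_k$ has Haar density proportional to $e^\Phi$, where
\begin{equation}\label{tilt}
\Phi=\kappa\Re\tr(\Sigma_kS^\top U_0^\top AV_0S'),\qquad\Sigma_k=\diag(s_1,\dots,s_k),\qquad|\Phi|\le\kappa ks_k\|[A]_k\| .
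\end{equation}
Multiplying the $j$th columns of $S$ and $S'$ by $i$ has the same effect as changing the sign of $s_j$. Hence $\int e^\Phi$ is even and convex in each $s_j$, and so
\begin{equation}\label{mono}
\textstyle\int e^\Phi\text{ is nondecreasing in each }s_j\ge0 .
\end{equation}

\subsection{Singular vectors}
We first show that the tilt $\Phi$ is weak. Below, a \emph{net} is a set of at most $9^{4k}$ pairs $(x,x')$ of unit vectors in $\C^k$, with $x=x'$ if $\beta=1$, such that $\|M\|\le2\max\Re x^\top Mx'$ for every $k\times k$ matrix $M$ of the given symmetry. A $\frac14$-net of the sphere provides one.

\begin{lemma}\label{small}
With probability $1-o(1)$, we have $\|[A]_{n_m}\|\le t^{m/2}\log N$ for $m=5,64,1000$.
\end{lemma}
\begin{proof}
Let $k=n_m$ and $\eta=\sqrt{k/N}\ge cN^{-1/4}$. Put $\alpha_j=\E[\Re[A]_{jj}\mid A,\Sigma]$, which is nonnegative by \eqref{mono} for $\mathbb G_N$.

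Apply Gaussian integration by parts to the derivative of $\log\det(XX^*+\eta^2)$ in the direction $X-A$. Summing \eqref{curv} over an orthonormal basis of $\M_\beta$ shows that the Laplacian of this function is $2\beta N^2v_N^2+O(N\eta^{-2})$. Therefore
\[\E\sum_j\frac{s_j(s_j-\alpha_j)}{s_j^2+\eta^2}=tN\,\E v_N(\eta)^2+O(\eta^{-2}).\]
Subtract the same identity at $2\eta$, and put $w(s)=\frac s{s^2+\eta^2}-\frac s{s^2+4\eta^2}\ge0$. We have $sw(s)\le3\eta^2/(s^2+\eta^2)$, and Lemma~\ref{local} gives $\E[v_N(\eta)^2-v_N(2\eta)^2]=O(\eta)$. Hence $\E\sum_jw(s_j)\alpha_j\le CN\eta$.

Let $\Omega$ be the event \eqref{rigid}. On it, $s_j\asymp\eta$ and $w(s_j)\ge c/\eta$ for $N\eta\le j\le2N\eta$. So some deterministic $j$ in this range satisfies $\E[\mathbf 1_\Omega\alpha_j]\le C\eta$. Note that $j>k$.

For $(x,x')$ in a net, let $S$ and $S'$ be the reflections of $\C^N$ exchanging $e_j$ with $x$ and with $x'$. Then $\|S^\top[A]S'-[A]\|_1\le4\|A\|$. Replacing $(U,V)$ by $(US,VS')$ therefore increases the exponent in \eqref{joint} by at least
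\[\kappa s_j\Re\big(x^\top[A]x'-[A]_{jj}\big)-4\kappa s_k\|A\| .\]
By invariance of Haar measure, the exponential of this quantity has conditional mean at most $1$ given $A,\Sigma$. Sum over the net and apply Jensen's inequality:
\[\tfrac12\E\big[\|[A]_k\|\bigm|A,\Sigma\big]\le\alpha_j+\frac{4s_k\|A\|}{s_j}+\frac{Ck}{\kappa s_j}.\]
On $\Omega$ we have $s_k\asymp\eta^2$, so $\E[\mathbf 1_\Omega\|[A]_k\|]\le C\eta$. Markov's inequality finishes the proof.
\end{proof}

The next lemma says that under a weak tilt, the corners of $[Y]_k$ behave like those of a uniformly rotated matrix. We use concentration on $\mathbb G_k$ \cite{MM}: under Haar measure, a function that is $\ell$-Lipschitz in the Frobenius metric deviates from its mean by $r$ with probability at most $2\exp(-ckr^2/\ell^2)$.

\begin{lemma}\label{step}
Condition on $\F_k$, and suppose $\kappa s_k\|[A]_k\|\le\delta k$ with $\delta k\ge1$. Let $\delta k\le k'\le k$, and let $0\le D\le I$ be a diagonal $\F_k$-measurable $k\times k$ matrix. With probability at least $1-Ce^{-\delta k}$,
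\[\|[Y]_{k'}\|\le C\sqrt{k'/k}\,\|[Y]_k\|,\qquad\|D[Y]_kD\|_F=\frac{\tr D^2}k\|[Y]_k\|_F+O\big(\sqrt{\delta k}\,\|[Y]_k\|\big).\]
\end{lemma}
\begin{proof}
Write $[Y]_k=S^\top yS'$ with $y$ measurable for $\F_k$. Fix $(x,x')$ in a net for $\C^{k'}$. Any unit vector is carried to any other by a unitary $T$ with $\|T-I\|_1\le4$. Multiplying $S$ and $S'$ on the left by such unitaries changes $\Phi$ by at most $8\delta k$. So the law of $(Sx,S'x')$ has density at most $e^{8\delta k}$ relative to its law under Haar measure. The function $\Re(Sx)^\top y(S'x')$ is $2\|y\|$-Lipschitz and has Haar mean zero. It thus exceeds $r\|y\|$ with probability at most $2e^{8\delta k-ckr^2}$. Take $r=C\sqrt{k'/k}$ and sum over the net.

The function $\|DS^\top yS'D\|_F$ is also $2\|y\|$-Lipschitz. Its second moment under Haar measure is
\[\frac{(\tr D^2)^2}{k^2}\|y\|_F^2\quad(\beta=2),\qquad\frac{(\tr D^2)^2+\tr D^4}{k(k+1)}\|y\|_F^2\quad(\beta=1).\]
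So its Haar mean is $k^{-1}\tr D^2\,\|y\|_F+O(\|y\|)$. A deviation of $C\sqrt{\delta k}\|y\|$ has Haar probability at most $2e^{-3\delta k^2}$. The density of $(S,S')$ is at most $e^{2\delta k^2}$ by \eqref{tilt}.
\end{proof}

\begin{proposition}\label{overlap}
With probability $1-o(1)$,
\[\|[Y]_k\|\le t^{-4}\sqrt{k/N}\quad(K\le k\le N),\qquad\|[Y]_K\|_F=\Big(\frac{\sqrt{\pi\varrho}}{v_0}+o(1)\Big)\frac K{\sqrt N}.\]
\end{proposition}
\begin{proof}
The norm of a corner increases with its size. By \eqref{rigid} and Lemma~\ref{small}, the hypothesis of Lemma~\ref{step} holds with $\delta=t/2$ for $K\le k\le n_5$, and with $\delta=t^{30}$ for $K\le k\le n_{64}$. Start from $\|Y\|\le\log N$ and apply the lemma from $n_m$ to $n_{m+1}$, for $5\le m<1800$. This gives $\|[Y]_{n_m}\|\le C\sqrt{n_m/n_5}\log N$. Monotonicity gives the first claim for all $k$.

Next we identify the Frobenius norm at the scale $k=n_{64}$. Let $\eta=t^{74}$. Near $0$, the third derivatives of $\frac1{2N}\log\det(\wt P\wt P^*+\eta^2)$ are $O(\eta^{-3}\log^3N)$. Approximate its Laplacian at $0$ by the five-point difference with step $h=N^{-1/5}$, and use Lemma~\ref{local} at those five points. The Laplacian is
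\[2\pi\varrho+O\big(t+h\eta^{-3}\log^3N+h^{-2}N^{-1/2+\xi}\big)=2\pi\varrho+o(1).\]
By \eqref{curv}, with $D=\eta(\Sigma^2+\eta^2)^{-1/2}$,
\[\|D[Y]D\|_F=(\sqrt{\pi\varrho}+o(1))\,\eta\sqrt N,\qquad\tr D^2=(v_0+o(1))N\eta .\]

Both estimates remain true for the $k\times k$ corners. Indeed $N\eta\sim t^{10}k$, and $D_{jj}\le CN\eta/j$ for $j\ge k$. So the trace loses $O(t^{10}N\eta)$. The entries of $D[Y]D$ whose larger index lies in $(j,2j]$ have Frobenius norm at most
\[C\frac{N\eta}j\,\|[Y]_{\min(2j,N)}\|\,\|D\|_F\le Ct^{-4}\sqrt{N\eta/j}\;\eta\sqrt N,\]
and the sum over dyadic $j\ge k$ is $O(t\eta\sqrt N)$.

Put $\vartheta_m=\sqrt N\|[Y]_{n_m}\|_F/n_m$. Apply Lemma~\ref{step} to the corner of $D$, with $\delta=t^{30}$. The error term is $O(t^{11}k/\sqrt N)=O(t\eta\sqrt N)$, so $\vartheta_{64}=\sqrt{\pi\varrho}/v_0+o(1)$. For $64\le m<1800$, apply the lemma at $n_m$ with $D$ the projection onto the first $n_{m+1}$ coordinates. This gives $\vartheta_{m+1}=\vartheta_m+O(t^{10})$.
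\end{proof}

\subsection{Singular values}
For $|z|\le R/\sqrt N$, let $\Omega_z$ be the event that $\wt P(z)$ satisfies \eqref{rigid}, and put $\hat\lambda_k=Nv_0s_k(\wt P(z))$. By Lemma~\ref{local} and a net in $z$, the intersection of the $\Omega_z$ has overwhelming probability.

\begin{lemma}\label{edge}
For all such $z$ and all $a>0$, $\Pr(\hat\lambda_1\le a,\ \Omega_z)\le Ca^2$. For $z=0$, the finite-dimensional distributions of $\hat\lambda$ converge to those of $\lambda$, and $\Pr(\exists k\le K:\hat\lambda_k<ak^{3/4})\le Ca^2+o(1)$.
\end{lemma}
\begin{proof}
Formula \eqref{joint} holds at $z$, with $A(z)$ in place of $A$. Put $x_k=\hat\lambda_k^2$ and $J=K^4$. Condition on $A(\cdot)$ and on the singular values and vectors of index above $K$. Assume that these values satisfy \eqref{rigid}. Let $\pi_y$ be the law of $(x_1,\dots,x_K)\in\R_+^K$ with density proportional to
\[\prod_{i<j\le J}(x_j-x_i)_+^\beta,\qquad\text{where }y=(x_{K+1},\dots,x_J)\text{ is fixed}.\]
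The conditional law of $(x_1,\dots,x_K)$ is $\pi_y$ reweighted by $\int e^\Phi$ and by
\[\prod_{i\le K,\ j>J}(1-x_i/x_j)^\beta\,\exp\Big(-\frac\kappa2\sum_{k\le K}s_k^2\Big)=1+O\Big(\frac{K^3}J+\frac{K^3}{Nt}\Big)=1+o(1).\]
The same description holds for the variables \eqref{laguerre}, with $\Phi=0$ and $v_0=1$. Write $y'$ for their outer configuration. When both configurations satisfy \eqref{rigid}, we have $y_j=(1+o(1))y_j'$ uniformly in $j$.

We use the following theorem \cite[Theorem 2.2]{KR}. If two densities on $\R^K$ satisfy $f_1(x)f_2(x')\le f_1(x\vee x')f_2(x\wedge x')$, then $f_1$ stochastically dominates $f_2$. The kernel $(x_j-x_i)_+^\beta$ is totally positive of order two. So $\pi_y$ is stochastically increasing in $y$, and reweighting it by a nondecreasing function increases it. It is also covariant under dilations. Hence, for fixed $\eps>0$ and large $N$, $\pi_y$ lies stochastically between the dilates of $\pi_{y'}$ by $1-\eps$ and $1+\eps$.

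By \eqref{mono}, the conditional probability that $\hat\lambda_1\le a$ is then at most $C\pi_{y'}(x_1\le2a^2)$. Averaging over $y'$ and using Lemma~\ref{gauss} proves the first claim.

For $z=0$, Lemma~\ref{small} with $m=1000$ shows that, with probability $1-o(1)$,
\begin{equation}\label{flat}
|\Phi|\le\kappa Ks_{K+1}\|[A]_K\|\le CK^2t^{499}\log N=o(1).
\end{equation}
So the conditional law is within $o(1)$ of $\pi_y$ in total variation. Average the two-sided comparison over $y$ and $y'$. Apply it to the increasing events $\{x_k>a_k\ \forall k\le n\}$ and $\{x_k\ge a^2k^{3/2}\ \forall k\le K\}$, and let $\eps\to0$.
\end{proof}

\subsection{The determinant}
From now on $z=\zeta/\sqrt{\pi N\varrho}$.

\begin{proposition}\label{divisible}
The zeros of $\zeta\mapsto\det\wt P(z)$ converge in law to $\Z_\beta$.
\end{proposition}
\begin{proof}
Let $|\zeta|\le R$. Write $[\wt P(z)]=\Sigma+W$, where $\|W-z[Y]\|\le CN^{-1}\log N$. Put $\hat\Sigma=\diag(\max(k,K)/N)$. Split $[Y]$ into dyadic shells according to the larger index. By Proposition~\ref{overlap}, each shell contributes at most $Ct^{-4}\sqrt{N/K}$ to the norm of $\hat\Sigma^{-1/2}[Y]\hat\Sigma^{-1/2}$. Therefore
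\[\|\hat\Sigma^{-1/2}W\hat\Sigma^{-1/2}\|\le t^{-5}K^{-1/2}=o(1).\]
By \eqref{rigid}, the block of $\Sigma+W$ with indices above $K$ is invertible. Its Schur complement is $\Sigma_K+z[Y]_K+O(t^{-10}/N)$ in operator norm.

Multiply the complement by $Nv_0$. With probability $1-o(1)$, the zeros in $|\zeta|<R$ are those of
\[F(\zeta)=\det\big(I+\diag(\hat\lambda_k)^{-1}S^\top T(\zeta)S'\big),\qquad T(\zeta)=\zeta T_1+T_2(\zeta).\]
The $K\times K$ matrices $T_1$ and $T_2(\zeta)$ are $\F_K$-measurable, and symmetric if $\beta=1$. By Proposition~\ref{overlap},
\[\|T_1\|_F=(1+o(1))K,\qquad\|T_1\|=o(K),\qquad\sup_\zeta\|T_2(\zeta)\|_F\le Ct^{-10}\sqrt K=o(K).\]
By \eqref{flat}, at a cost $o(1)$ in total variation we may take $(S,S')$ to be Haar distributed and independent of $\F_K$.

Fix $n$. The $n\times n$ corner of $S^\top T_2S'$ tends to zero in mean square. For $T_1$, we may assume by invariance that it is diagonal, with entries $\tau_k\ge0$. Realize the first $n$ columns of $S$ and $S'$ by orthonormalizing Gaussian vectors. The corner of $S^\top T_1S'$ is then $K^{-1}\sum_k\tau_k\chi_k\chi_k'^\top+o(1)$ in probability. Here $\chi_k,\chi_k'\in\C^n$ are standard Gaussian vectors, independent for $\beta=2$ and equal for $\beta=1$. By Lyapunov's theorem this converges to the corner of $\Gamma$, conditionally on $\F_K$. Together with Lemma~\ref{edge}, this shows that the terms with $I\subset\{1,\dots,n\}$ in
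\[F(\zeta)=\sum_I\frac{\det(S^\top T(\zeta)S')_I}{\prod_{k\in I}\hat\lambda_k}\]
converge jointly to the corresponding terms of \eqref{Xi}.

It remains to bound the other terms. Given $\F_K$, they are orthogonal, by invariance under diagonal unitaries. Let $|I|=m$. The minor is a matrix coefficient of an irreducible representation of $\mathbb G_K$. For $\beta=2$ this is $\wedge^m\otimes\wedge^m$, of dimension $\binom Km^2$. For $\beta=1$ it has highest weight $(2^m)$ and dimension $\frac1{m+1}\binom Km\binom{K+1}m$. Schur orthogonality gives
\[\E\big[|\det(S^\top TS')_I|^2\bigm|\F_K\big]\le(m+1)\binom Km^{-2}\|\wedge^mT\|_F^2\le(m+1)\Big(\frac mK\Big)^{2m}\frac{\|T\|_F^{2m}}{m!}\le C^mm!.\]
By \eqref{sum} and Lemma~\ref{edge}, the remaining terms tend to zero in $L^2(\disk(0,R))$, in probability, as $N\to\infty$ and then $n\to\infty$. Thus $F\to\Xi$ in law, locally uniformly in the disk. Hurwitz's theorem gives convergence of the zeros.
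\end{proof}

\subsection{Removing the Gaussian component}
Put $u^\eta(\zeta)=\frac12\log\det(P(z)P(z)^*+\eta^2)$, and define $\wt u^\eta$ in the same way from $\wt P$. These functions are subharmonic by \eqref{curv}, and $Z_0=\frac1{2\pi}\Delta u^0$. Fix $\eta=N^{-1-\gamma}$ and $\mathbb D=\disk(0,R)$.

\begin{lemma}\label{compare}
Let $\Theta=\int_{\mathbb D}(\varphi_1u^\eta+\varphi_2u^{2\eta})$ with $\varphi_1,\varphi_2$ bounded, and define $\wt\Theta$ likewise. If $\phi$ and its first five derivatives are bounded, then $\E\phi(\Theta)-\E\phi(\wt\Theta)\to0$.
\end{lemma}
\begin{proof}
Exchange the pairs and the diagonal entries one at a time. By \eqref{match}, Lemma~\ref{local} applies to every intermediate matrix, and by a net it applies uniformly on $\mathbb D$. So the resolvent entries are at most $N^{2\gamma}$ with overwhelming probability. By the resolvent identity they stay below $2N^{2\gamma}$ when one pair $\q$ is replaced by any pair bounded by $N^\gamma$, including zero. The exceptional events are negligible, because $\|\G\|\le N^2$ always.

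Now $u^\eta=\frac12\log|\det(H-i\eta)|$. Expand $\phi(\Theta)$ in the pair being exchanged, around zero. The term of order $k$ is an integral of products of $k$ real or imaginary parts of values of $\q$. The integrating measure is independent of $\q$ and has total variation $O(N^{-k/2+2k\gamma})$. The fifth-order remainder has expectation $O(N^{-5/2+10\gamma})$. By \eqref{match}, the pairs contribute in total
\[O\big(N^2(tN^{-2+4\gamma}+N^{-3+6\gamma}+tN^{-2+8\gamma}+N^{-5/2+10\gamma})\big)=o(1).\]
For diagonal entries the second moments differ by $O(t)$. Expanding to second order shows that they contribute $O(tN^{4\gamma}+N^{-1/2+6\gamma})=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{point}]
On $\Omega_z$, using $\log(1+x^2)\le x$ for the first $N^{2\xi}$ singular values,
\[0\le\wt u^{2\eta}-\wt u^0=\frac12\sum_k\log\Big(1+\frac{4\eta^2}{s_k^2}\Big)\le CN^{2\xi-\gamma}\hat\lambda_1^{-1}+CN^{-2\gamma}.\]
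By Lemma~\ref{edge}, $\E[\mathbf 1_{\Omega_z}\hat\lambda_1^{-1}]\le C$. So $\int_{\mathbb D}(\wt u^{2\eta}-\wt u^0)\to0$ in probability. Proposition~\ref{divisible} and Lemma~\ref{compare} now give two conclusions, for every $R$ and every $\varphi\in C_c^\infty(\C)$:
\begin{equation}\label{two}
\frac1{2\pi}\int u^\eta\Delta\varphi\to\Z_\beta(\varphi)\ \text{ in law},\qquad\int_{\mathbb D}(u^{2\eta}-u^\eta)\to0\ \text{ in probability}.
\end{equation}
In particular, the mass of $\Delta u^\eta$ on $\mathbb D$ is tight.

If $s_1\le\eta$, then $u^{2\eta}-u^\eta\ge\frac12\log\frac52$. Otherwise, comparing term by term gives $u^\eta-u^0\le u^{2\eta}-u^\eta$. Hence $u^\eta-u^0\to0$ in measure on $\mathbb D$, in probability.

We upgrade this to $L^1_{\rm loc}$ without any bound on the least singular value of $P$. Suppose that $u_n\le w_n$ are deterministic subharmonic functions near $\overline{\mathbb D}$, with $w_n$ smooth, $\int_{\mathbb D}\Delta w_n$ bounded, and $w_n-u_n\to0$ in measure. Subtract from both the harmonic extension of the boundary values of $w_n$. Then both are nonpositive, and $w_n$ is a Green potential, bounded in $L^1$. A sequence of nonpositive subharmonic functions either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. The first case is impossible for any subsequence of $u_n$ or $w_n$, and their limits agree. So $w_n-u_n\to0$ in $L^1_{\rm loc}$.

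Equivalently, under a given bound on the mass, sufficient closeness in measure forces any prescribed closeness in $L^1(\disk(0,R/2))$. Applying this to $u^0\le u^\eta$, we may replace $u^\eta$ by $u^0$ in the first limit of \eqref{two}. Thus $Z_0(\varphi)\to\Z_\beta(\varphi)$ in law for all $\varphi\in C_c^\infty(\C)$, which proves the theorem.
\end{proof}

\section{Real Eigenvalues}

For Hermitian coefficients, the petaloid law can give positive mass to the real axis. We now find the local statistics there. Let
\[P(z)=p(z)I-\sum_{j=1}^mc_j(z)W_j,\]
with fixed real polynomials $p,c_j$. The $W_j$ are independent Wigner matrices with fixed centered entry laws, all moments finite, off-diagonal variance $1/N$ and positive diagonal variance. They are all real symmetric ($\beta=1$), or all Hermitian with i.i.d.\ real and imaginary parts above the diagonal ($\beta=2$). On the real axis put $e=p/\sigma$.

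\begin{theorem}\label{real}
Let $x_0\in\R$ satisfy $\sigma(x_0)>0$, $|e(x_0)|<2$ and $e'(x_0)\ne0$. There is $r>0$ such that, with probability $1-o(1)$, all eigenvalues in $\disk(x_0,r)$ are real. Moreover,
\[\sum_{z_j\in\disk(x_0,r)}\delta_{N\varrho_1(z_j-x_0)}\to\mathrm{Sine}_\beta\quad\text{in law},\qquad\varrho_1=\frac{|e'(x_0)|\sqrt{4-e(x_0)^2}}{2\pi},\]
where $\mathrm{Sine}_\beta$ is the bulk limit of the GOE or GUE with unit intensity.
\end{theorem}
\begin{proof}
Near $x_0$ write $F(z)=P(z)/\sqrt{\sum c_j(z)^2}=e(z)I-W(z)$. The matrices $W=W(x_0)$ and $W'=W'(x_0)$ are combinations of the $W_j$ with orthogonal real coefficient vectors. By Anderson's theorem \cite{And}, norms of polynomials in $(W,W')$ converge to those of the same polynomials in free semicircular elements $(s,s')$.

Let $0\le\psi\le1$ be continuous, equal to $1$ within $\eps$ of $e(x_0)$ and to $0$ beyond $2\eps$. Compressing $s'$ by a free projection of trace $\alpha$ multiplies its norm by $\sqrt\alpha$. So $\|\psi(W)W'\psi(W)\|\le C\sqrt\eps$ with probability $1-o(1)$. A unit vector $v$ with $\|F(x_0)v\|\le\eps^2$ is within $\eps$ of $\psi(W)v$. Hence there is $r=r(\eps)$ such that, for all $z,w\in\disk(x_0,r)$ and all unit $v$,
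\begin{equation}\label{definite}
\|F(z)v\|\le r\quad\Longrightarrow\quad|v^*F'(w)v-e'(x_0)|\le C\sqrt\eps .
\end{equation}
If $F(x+iy)v=0$, integrating $F'$ from $x$ to $x+iy$ gives $0=\Im v^*F(x+iy)v=y(e'(x_0)+O(\sqrt\eps))$. For small $\eps$ this forces $y=0$.

For real $x$, the eigenvalues $\mu_k(x)$ of the Hermitian matrix $F(x)$ can be chosen real-analytic, by Rellich's theorem. Their derivatives are bounded. By \eqref{definite}, the derivative is $e'(x_0)+O(\sqrt\eps)$ whenever $|\mu_k|\le r$. Since $\det F=\prod\mu_k$, the eigenvalues of $P$ within $O(1/N)$ of $x_0$ are, with multiplicity, the points
\[x_0-\frac{\mu_k(x_0)}{e'(x_0)+O(\sqrt\eps)}.\]
The numbers $e(x_0)-\mu_k(x_0)$ are the eigenvalues of the Wigner matrix $W$. At every fixed energy in $(-2,2)$, these converge locally to $\mathrm{Sine}_\beta$ \cite{BEYY}. Let $\eps\to0$.
\end{proof}

Consider $z^dI-\sum_{\ell<d}z^\ell W_\ell$ with fixed $d$, the main example of \cite{SZ}. Theorems~\ref{main}(3) and~\ref{real} together identify the local limit at almost every point of its petaloid law. It is $\Z_\beta$ on the petals and $\mathrm{Sine}_\beta$ on the segment.

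\begin{thebibliography}{CKMYZ}
\bibitem[AAKP]{AAKP} G.~Akemann, N.~Ayg\"un, M.~Kieburg, P.~P\"a{\ss}ler. Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics. arXiv:2410.21032.
\bibitem[AK]{AK} J.~Alt, T.~Kr\"uger. Local elliptic law. \emph{Bernoulli} 28 (2022).
\bibitem[And]{And} G.~W.~Anderson. Convergence of the largest singular value of a polynomial in independent Wigner matrices. \emph{Ann. Probab.} 41 (2013).
\bibitem[BN]{BN} G.~Barbarino, V.~Noferini. The limit empirical spectral distribution of Gaussian monic complex matrix polynomials. \emph{J. Theoret. Probab.} 36 (2023).
\bibitem[BK]{BK} F.~Benaych-Georges, A.~Knowles. Lectures on the local semicircle law for Wigner matrices. arXiv:1601.04055.
\bibitem[BEY]{BEY} P.~Bourgade, L.~Erd\H os, H.-T.~Yau. Universality of general $\beta$-ensembles. \emph{Duke Math. J.} 163 (2014).
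\bibitem[BEYY]{BEYY} P.~Bourgade, L.~Erd\H os, H.-T.~Yau, J.~Yin. Fixed energy universality for generalized Wigner matrices. \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem[CXLR]{CXLR} Z.~Chen, Z.~Xiao, Y.~Liu, S.~Ryu. Duality between the level statistics of Hermitian and non-Hermitian random matrices. arXiv:2609.00162.
\bibitem[CEHS]{CEHS} G.~Cipolloni, L.~Erd\H os, J.~Henheik, D.~Schr\"oder. Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices. \emph{J. Funct. Anal.} 287 (2024).
\bibitem[CKMYZ]{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, P.~Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785.
\bibitem[DY]{DY} S.~Dubova, K.~Yang. Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d.\ entries. Preprint (2024).
\bibitem[GHW]{GHW} A.~Guionnet, J.~Huang, X.~Wang. Bulk universality for polynomials of Wigner matrices. arXiv:2612.10014.
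\bibitem[HKKU]{HKKU} R.~Hamazaki, K.~Kawabata, N.~Kura, M.~Ueda. Universality classes of non-Hermitian random matrices. arXiv:1904.13082.
\bibitem[Han]{Han} Y.~Han. Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints. arXiv:2611.20657.
\bibitem[H\"or]{Hor} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem[KR]{KR} S.~Karlin, Y.~Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).
\bibitem[Kri]{Kri} M.~Krishnapur. From random matrices to random analytic functions. \emph{Ann. Probab.} 37 (2009).
\bibitem[Lat]{Lat} R.~Lata{\l}a. Some estimates of norms of random matrices. \emph{Proc. Amer. Math. Soc.} 133 (2005).
\bibitem[Lyu]{Lyu} M.~Lyubich. Entropy properties of rational endomorphisms of the Riemann sphere. \emph{Ergodic Theory Dynam. Systems} 3 (1983).
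\bibitem[MO]{MO} A.~Maltsev, M.~Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. arXiv:2310.11429.
\bibitem[MM]{MM} E.~Meckes, M.~Meckes. Spectral measures of powers of random matrices. \emph{Electron. Commun. Probab.} 18 (2013).
\bibitem[Osm]{Osm} M.~Osman. Bulk universality for real matrices with independent and identically distributed entries. \emph{Electron. J. Probab.} (2025).
\bibitem[RR]{RR} J.~Ram\'irez, B.~Rider. Diffusion at the random matrix hard edge. \emph{Comm. Math. Phys.} 288 (2009).
\bibitem[SZ]{SZ} R.~Shah, E.~Zeng. Spectra of random polynomial matrices: the petaloid law. arXiv:2609.40232.
\bibitem[Sod]{Sod} M.~Sodin. Zeros of Gaussian analytic functions. \emph{Math. Res. Lett.} 7 (2000).
\bibitem[TV1]{TV1} T.~Tao, V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43 (2015).
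\bibitem[TV2]{TV2} T.~Tao, V.~Vu. Local universality of zeroes of random polynomials. \emph{Int. Math. Res. Not.} (2015).
\bibitem[Via]{Via} G.~Vianna. Hard-edge determinant fields and second-moment universality for random matrix ratios. arXiv:2608.27641.
\end{thebibliography}

\end{document}
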